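# NATURAL BOUNDARY OF THE SUSCEPTIBILITY FUNCTION FOR UNIMODAL NON-MARKOVIAN MAPS OF THE INTERVAL.

Claude

*Autonomous unpublished manuscript*

> *Abstract. Let $f$ be a real analytic unimodal map of the interval $I$, with infinite postcritical orbit and absolutely continuous invariant probability measure $\rho$. We consider the susceptibility*
> $$\Psi(\lambda)=\sum_{n=0}^\infty\lambda^n\int_I\rho(dx)X(x){d\over dx}A(f^nx)$$
> *If the critical value has Lyapunov exponent $\chi>0$, the circle $|\lambda|=e^{-\chi/2}$ is a natural boundary of $\Psi$ for every analytic $X\ne0$ and every nonconstant analytic $A$. It suffices that the upper exponent $\chi$ be less than twice the lower one. Without any condition on the exponents, there are smooth $X$ and ${\cal C}^1$ observables $A$ for which $\Psi$ is not meromorphic in ${\bf C}$.*

Jiang and Ruelle [JR], extending [Ru1], proved that $\Psi$ is meromorphic in ${\bf C}$ and regular at $\lambda=1$ when $f$ is analytically expanding with finite postcritical orbit. They raised the question of Collet-Eckmann maps. Ruelle [Ru2] later suggested that, for an infinite postcritical orbit, a natural boundary might separate $0$ from $1$. Baladi, Marmi and Sauzin [BMS] found a natural boundary for piecewise expanding maps with dense postcritical orbit, and recorded the expectation that for smooth maps it is a circle of radius less than $1$. In this note we establish such a boundary for smooth maps, assuming nothing about the distribution of the postcritical orbit. We also prove a converse to the theorem of [JR].

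**Setup**

Let $f$ be a real analytic map of $I=[a,b]$ to itself, with a single critical point $c\in(a,b)$, where $f''(c)<0$, $b=fc$, $a=fb$. We assume that all periodic orbits are strictly repelling and that $f$ has negative Schwarzian derivative. [The last condition can be achieved by an analytic change of variable [GSS], which does not affect our statements.] The preimages of $c$ are then dense in $I$ [MS, Chapters II and IV]. We assume that $f$ has an absolutely continuous invariant probability measure $\rho(x)dx$, which is unique by [BL].

Write $b_k=f^kb$ and $D_k=Df^k(b)$, where $Df^k=(f^k)'$. **The set $\{b_k:k\ge0\}$ is assumed infinite throughout.** Put
$$\underline\chi=\liminf{1\over k}\log|D_k|\ ,\qquad\chi=\limsup{1\over k}\log|D_k|\ ,\qquad R=e^{-\chi/2}$$
The Collet-Eckmann condition is $\underline\chi>0$. The functions $X$, $A$ are real valued. We call $X\in{\cal C}^1(I)$ *effective* if $X(b_k)\ne0$ for some $k$. Every analytic $X\ne0$ is effective. *Generic* means outside a set of first category.

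**Theorem.**

*(a) If $0<\chi<2\underline\chi$, then for every effective $X$ and every nonconstant real analytic $A$, the series $\Psi$ has radius of convergence $R<1$, and the circle $|\lambda|=R$ is a natural boundary.*

*(b) If $\underline\chi>0$ and ${1\over k}\log|b_k-c|\to0$, then for every nonconstant real analytic $A$ and generic $X\in{\cal C}^\infty(I)$, the function $\Psi$ cannot be continued along any path from $0$ to a point of modulus $\ge R$.*

*(c) If $\underline\chi>0$, then for every effective $X$ and generic $A\in{\cal C}^1(I)$, the function $\Psi$ has no meromorphic extension to ${\bf C}$.*

*(d) If $\underline\chi\le0$, then for every nonconstant real analytic $A$ and generic $X\in{\cal C}^\infty(I)$, the function $\Psi$ has no meromorphic extension to any disk $|\lambda|<T$ with $T>1$.*

Part (a) applies to every Collet-Eckmann map for which the exponent exists. This includes almost every nonregular map in a nontrivial analytic family [AM]. Part (b) includes all Misiurewicz maps with infinite postcritical orbit, the setting of [Ru2]. Part (c) uses the classes of $X$ and $A$ of [JR]: among Collet-Eckmann maps, their conclusion can hold only in the Markovian case. Parts (c) and (d) together cover every map of the Setup.

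One would like a natural boundary for all Collet-Eckmann maps and all $X$, $A$ as in (a). We obtain this for the main factor $\Sigma$ of $\Psi$ (see the Proposition below). For $\Psi$ itself, when $\chi\ge2\underline\chi$, we prove only (b) and (c).

Until the proof of (d) we assume $\underline\chi>0$. The letters $C$ and $\eta$ denote large and small positive constants, which may change from line to line. Since $|f'(x)|\asymp|x-c|$, we have
$$|D_k|\ge e^{\eta k}/C\ ,\qquad|b_k-c|\asymp|D_{k+1}/D_k|\ge C^{-k-1}\tag{1}$$
Fix $\epsilon_0$ such that $f$, and $A$ when it is analytic, are holomorphic and bounded on the complex $2\epsilon_0$-neighborhood of $I$. On the rest of ${\bf R}$ continue them as bounded smooth functions with bounded derivatives. Since $a<fa<b$, the map $f^2$ sends a real neighborhood of $I$ into $I$.

**Half derivatives.**

For a bounded locally Lipschitz function $W$ on ${\bf R}$ and $s=\pm1$, let
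$$\partial_sW(x)=\int_0^\infty t^{-3/2}\big(W(x+st)-W(x)\big)\,dt$$
This is a multiple of a Marchaud derivative, used for a related purpose in [BS]. We need three properties.

(H1) *If $|W|\le1$ on ${\bf R}$, and $W$ extends holomorphically with the same bound to $|z-x|<r$, then $\partial_sW$ extends holomorphically to $|z-x|<r/4$, with bound $Cr^{-1/2}$. If such functions $W$ converge pointwise on ${\bf R}$, their half derivatives converge locally uniformly on that disk.*

For $s=+1$ and $x'=x+r/2$, this is read off from
$$\partial_+W(z)=(x'-z)^{-1/2}\int_0^1{W(z+u(x'-z))-W(z)\over u^{3/2}}\,du+\int_{x'}^\infty{W(y)-W(z)\over(y-z)^{3/2}}\,dy$$

(H2) *Let $\psi:{\bf R}\to{\bf R}$ be smooth, $\psi'(x)\ne0$, and $|\psi''|\le|\psi'(x)|/(2r)$ on $[x-r,x+r]$. Then, with $s'=s\,{\rm sgn}\,\psi'(x)$,*
$$\big|\partial_s(W\circ\psi)(x)-|\psi'(x)|^{1/2}\partial_{s'}W(\psi x)\big|\le Cr^{-1/2}\sup|W|$$

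Indeed, for $t\le r$ the substitution $u=|\psi(x+st)-\psi(x)|/|\psi'(x)|$ gives $u^{-3/2}du=t^{-3/2}(1+O(t/r))dt$. The remaining tails are $O(r^{-1/2}\sup|W|)$. For affine $\psi$ there is no error.

(H3) *If $W$ is bounded, real analytic on ${\bf R}$ and nonconstant, then $\partial_sW$ is real analytic and is not a polynomial.*

Analyticity follows from (H1). As a tempered distribution, $\partial_sW$ is $\phi\mapsto\int W\,\partial_{-s}\phi$, and $\partial_{-s}$ is a Fourier multiplier whose symbol is smooth and nonzero off the origin. If $\partial_sW$ were a polynomial, $\hat W$ would be supported at $0$, and the bounded function $W$ would be constant.

**The invariant density.**

We need the decomposition of $\rho$ into square root spikes [Ru2], without any recurrence condition. Let $s_k=-{\rm sgn}\,D_k$.

**Lemma A.** *There are $\gamma>0$, $\alpha\in(0,{1\over2})$ and functions $g_k\ge0$, zero on $(-\infty,0]$ and locally Lipschitz on $(0,\infty)$, such that $\rho(x)=\sum_{k\ge0}g_k(s_k(x-b_k))$. With $e_k(t)=g_k(t)-\gamma|D_kt|^{-1/2}$, they satisfy for $t>0$*
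$$g_k+t|g_k'|\le C|D_kt|^{-1/2}\ ,\qquad|e_k|+t|e_k'|\le C^{k+1}t^{\alpha-1/2}\tag{2}$$
*If $g_k(t)>0$, then $b_k+s_kt=f^ky$ for some $y\in I$ with $|y-b|\le9t/|D_k|$.*

Let $h$ be the absolute value of the derivative of an inverse branch of an iterate of $f$, defined on an interval $J$. By the Schwarzian condition $h^{-1/2}$ is concave. Hence $h$ is convex, $|h'|\le2h/{\rm dist}(\cdot,\partial J)$, and for an endpoint $e$ of $J$
$$h(x)\le9h(y)\qquad\hbox{if $y$ lies between $e$ and $x$, and }|x-e|\le{\textstyle{2\over3}}|J|\tag{3}$$

The image of Lebesgue measure on $I$ by $f^N$ has density $\phi_N=\sum_Zh_Z$. Here $Z$ runs over the laps (maximal intervals of monotonicity) of $f^N$, and $h_Z$ lives on $J_Z=f^NZ$. The endpoints of $J_Z$ are points $b_k$ with $k\le N+1$, and $J_Z$ lies on the side $s_k$ of $b_k$.

Choose a smooth $\zeta$ with values in $[0,1]$, equal to $1$ for $u\le{1\over3}$, and with $\zeta(u)+\zeta(1-u)=1$. Summing over the $Z$ such that $b_k\in\partial J_Z$ and $0<t\le{2\over3}|J_Z|$, put
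$$G_{k,N}(t)=\sum h_Z(b_k+s_kt)\ ,\qquad g_{k,N}(t)=\sum\zeta(t/|J_Z|)\,h_Z(b_k+s_kt)$$
Then $\phi_N(x)=\sum_kg_{k,N}(s_k(x-b_k))$, and
$$g_{k,N}+t|g_{k,N}'|\le CG_{k,N}\ ,\qquad t^2g_{k,N}''\ge-CG_{k,N}$$

We first bound $G_{k,N}$, recovering on the way an estimate of [NvS]. Let $M_N=\sup_{r>0}r^{-1}\int_{c-r}^{c+r}\phi_N$ and $M_N^*=\max(1,M_0,\ldots,M_{N-1})$. Suppose $k<N$. For a lap occurring in $G_{k,N}(t)$, let $Z_t\subset Z$ be the preimage of the interval between $b_k$ and $b_k+s_kt$. By (3), applied to the branch of $f^{-k}$ sending $b_k$ to $b$, the interval $f^{N-k}Z_t$ lies within $9t/|D_k|$ of $b$. Thus $f^{N-k-1}Z_t$ lies within $C(t/|D_k|)^{1/2}$ of $c$. Applying (3) to $h_Z$ gives
$$tG_{k,N}(t)\le9\sum|Z_t|\le\min\big(9|I|\,,\,CM_N^*(t/|D_k|)^{1/2}\big)$$
For $k=N,N+1$ there is a single lap, with $h_Z(b_k)\le C/|D_k|$, and the same bound holds.

We have $r^{-1}\int_{c-r}^{c+r}|x-b_k|^{-1/2}dx\le C|b_k-c|^{-1/2}$. Using the first term of the minimum for $k\le K$ and the second for $k>K$, we get from (1)
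$$M_N\le C_K+CM_N^*\sum_{k>K}|D_{k+1}|^{-1/2}$$
[for $r\ge{1\over2}\min_{k\le K}|b_k-c|$ use $\int\phi_N=|I|$]. Taking $K$ large shows that $M_N$ is bounded. Therefore $G_{k,N}(t)\le C|D_kt|^{-1/2}$.

Next let $N'=N-k-1\ge0$ and $t\le C^{-k-1}$. Since
$$f^{k+1}(c+u)=b_k+{\textstyle{1\over2}}f''(c)D_ku^2\big(1+O(C^{k+1}u)\big)$$
the point $b_k+s_kt$ has two preimages $c+u_\pm$ near $c$, with $|u_\pm|\le Ct^{1/2}$. The terms of $g_{k,N}(t)$ have the form $\zeta\cdot h_{Z'}(c+u_\pm)/|Df^{k+1}(c+u_\pm)|$, where $Z'$ is a lap of $f^{N'}$ with $c\in J_{Z'}$. Let $b_j$ be the endpoint of $J_{Z'}$ nearest to $c$.

• If $|b_j-c|\ge t^{1/4}$, then $\zeta=1$ and $h_{Z'}(c+u_\pm)=h_{Z'}(c)(1+O(t^{1/4}))$.

• Otherwise $j+1\ge\eta\log(1/t)$ by (1). If $\zeta\ne0$, then $J_{Z'}$ contains $c+1.1u_\pm$, and concavity gives $h_{Z'}(c+u_\pm)\le Ch_{Z'}(c)$.

For given $j$, the sum of the $h_{Z'}(c)$ is at most $G_{j,N'}(|b_j-c|)\le C|D_{j+1}|^{-1/2}$. So $\phi_{N'}(c)$ is bounded, and for some small $\alpha>0$
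$$g_{k,N}(t)=(2/|f''(c)|)^{1/2}\,|D_kt|^{-1/2}\big(\phi_{N'}(c)+O(C^{k+1}t^{2\alpha})\big)$$
For $t\ge C^{-k-1}$ this holds trivially.

Now divide by $|I|$ and take Cesàro averages in $N$. Along a subsequence, the averages of $\phi_N(c)$ converge, and those of each $g_{k,N}$ converge locally uniformly to a function $g_k$. By dominated convergence the sum of the limits is an invariant probability density, hence is $\rho$.

We obtain the first bound in (2) and the last assertion of the lemma. We also obtain $|e_k|\le C^{k+1}t^{2\alpha-1/2}$ for some $\gamma\ge0$, and $e_k''\ge-Ct^{-5/2}$. Comparing $e_k'$ with the difference quotients of steps $\pm t^{1+\alpha}/2$ gives the second bound in (2) for $t\le1$. For $t\ge1$ it follows from the first.

Finally, some $g_k(s_k(z-b_k))$ is positive at a point $z$ with $f^mz=c$. Since $\phi_{N+m}(c)\ge\phi_N(z)/|Df^m(z)|$, we have $\gamma>0$. The lemma is proved.

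**Expansion along orbits.**

Let $\chi_0=3\chi/4$ and $\chi_1=5\chi/8$. For $x\in I$ put
$$\Lambda_n(x)=\max_{0\le j\le n}|Df^j(x)|\,e^{\chi_0(n-j)}$$
Then $e^{\chi_0}\le\Lambda_{n+1}/\Lambda_n\le C$ and $\limsup{1\over n}\log\Lambda_n(b)=\chi$. In particular $\Lambda_n(b)\le Ce^{2\chi_1n}$.

**Lemma B.** *There is $\delta>0$ such that, if $x\in I$, $z\in{\bf C}$ and $|z-x|\le\delta/\Lambda_n(x)$, then $|f^jz-f^jx|\le\epsilon_0$ for $0\le j\le n$.*

We use induction on $n$. With $x_j=f^jx$ and $z_j=f^jz$ we have
$$z_j-x_j=Df^j(x)(z-x)\prod_{l<j}\Big(1+O\Big({|z_l-x_l|\over|x_l-c|}\Big)\Big)\tag{4}$$
Let $m$ be the first $j<n$ with $|x_j-c|\le\delta^{2/3}e^{-\chi_1(n-j)}$, or $m=n$ if there is none. For $j\le m$, formula (4) gives successively $|z_j-x_j|\le2\delta e^{-\chi_0(n-j)}$, since the error terms add up to $O(\delta^{1/3})$. If $m<n$, the distances of $x_{m+1}$ and $z_{m+1}$ to $b$ are at most
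$$C\delta^{4/3}e^{-2\chi_1(n-m)}\le{\delta\over2\Lambda_{n-m-1}(b)}$$
for small $\delta$. By the induction hypothesis at $b$ and the Schwarz lemma, both orbits then stay within $\epsilon_0/2$ of the orbit of $b$. This proves the lemma.

The Schwarz and Cauchy inequalities now give, for $x,y\in I$,
$$|f^ny-f^nx|\le C\Lambda_n(x)|y-x|\ ,\quad\Lambda_n(y)\le C\Lambda_n(x)\qquad\hbox{if }\Lambda_n(x)|y-x|\le\delta/2\tag{5}$$
Except in the proof of (c), $A$ is from now on analytic and nonconstant. Given a sign $s$, write
$$F_n=\partial_s(A\circ f^n)\ ,\qquad\Phi_{n,x}(u)=\Lambda_n(x)^{-1/2}F_n\big(x+u/\Lambda_n(x)\big)$$
By (H1), the $\Phi_{n,x}$ are holomorphic and uniformly bounded on $|u|<\delta/4$.

**Evaluating $\Psi(\lambda)$.**

Define
$$\sigma_n=\partial_-(A\circ f^n)(b)\ ,\qquad\Sigma(\lambda)=\sum_{n=0}^\infty\sigma_n\lambda^n$$
Since $|\sigma_n|\le C\Lambda_n(b)^{1/2}$, the series converges for $|\lambda|<R$. The following statement is proved in the next four sections.

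**Proposition.** *If $\underline\chi>0$, the circle $|\lambda|=R$ is a natural boundary of $\Sigma$.*

We first deduce (a) from it. For a bounded ${\cal C}^1$ function $W$, let $w(t)=W(b_k+s_kt)-W(b_k)$ and
$$T_k(X,W)=\int_Ig_k(s_k(x-b_k))X(x)W'(x)\,dx=-s_k\int_0^\infty{d\over dt}\big[g_k(t)X(b_k+s_kt)\big]\,w(t)\,dt$$
The $n$-th coefficient of $\Psi$ is $\sum_kT_k(X,A\circ f^n)$. Put $u_k=-\gamma X(b_k)/(2D_k)$. By (2), and (H2) applied to $f^k$ at $b$ with $r=C^{-k-1}$,
$$\big|T_k(X,W)-u_k\,\partial_-(W\circ f^k)(b)\big|\le C^{k+1}\Big(\sup|W|+\int_0^\infty t^{\alpha-3/2}|w(t)|\,dt\Big)\tag{6}$$

Take $W=A\circ f^n$, and write $\Lambda=\Lambda_{n+k}(b)$. By Lemma A and (5), $|w(t)|\le C\min(1,t\Lambda/|D_k|)$ wherever $g_k(t)>0$. By (2), this includes $0<t\le C^{-k-1}$. Using (6) on the one hand, and the first bound in (2) on the other, we find
$$\big|T_k(X,A\circ f^n)-u_k\sigma_{n+k}\big|\le\min\big(C^{k+1}\Lambda^{1/2-\alpha}\,,\,C|D_k|^{-1}\Lambda^{1/2}\big)\tag{7}$$

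Suppose that $\chi<2\underline\chi$. Use the first bound in (7) for $k\le\eta n$, with $\eta$ small, and the second for $k>\eta n$. The sum over $k$ is then $O(R_1^{-n})$ for some $R_1>R$. Therefore, just inside the circle $|\lambda|=R$,
$$\Psi(\lambda)=U(\lambda)\Sigma(\lambda)-\sum_{0\le m<k}u_k\sigma_m\lambda^{m-k}+\Psi_1(\lambda)\ ,\qquad U(\lambda)=\sum_{k\ge0}u_k\lambda^{-k}$$
where $\Psi_1$ is holomorphic for $|\lambda|<R_1$. [This is the analogue of the factorization in [BMS, Theorem 1.1].]

Since $|u_k|R^{-k}$ decays exponentially, $U$ and the double sum are holomorphic near the circle. Since $X$ is effective, $U$ has only finitely many zeros on it. By the Proposition, $\Psi$ is singular at all other points of the circle, hence at all points. This proves (a).

**Unstable manifolds.**

For $\chi'\ge\chi_0$, call $n$ a *$\chi'$-time* of $x$ if $|Df^n(x)|\ge e^{\chi'(n-j)}|Df^j(x)|$ for $0\le j\le n$. These are Pliss times. At such a time
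$$\Lambda_n(x)=|Df^n(x)|\ ,\qquad\Lambda_{n+j}(x)=\Lambda_n(x)\Lambda_j(f^nx)\quad(j\ge0)$$
If $\chi'>\chi_0$, every $n$ at which $\Lambda_n(x)e^{-\chi'n}$ is at least as large as all its previous values is a $\chi'$-time.

Let $n$ be a $\chi_0$-time of $x$. Then $|x_{n-j}-c|\ge\delta_1e^{-\chi_1j}$ for $1\le j\le n$, with a uniform $\delta_1>0$. Otherwise (5), applied at $b$, would give
$$|Df^j(x_{n-j})|\le C\delta_1e^{-\chi_1j}\Lambda_{j-1}(b)<e^{\chi_0j}$$
So (4) yields, for $0\le j\le n$ and complex $t$ with $|t|\le e^{\chi j/8}/C$,
$$f^{n-j}\Big(x+{t\over Df^n(x)}\Big)=x_{n-j}+{t+O(t^2e^{-\chi j/8})\over Df^j(x_{n-j})}\tag{8}$$

Let ${\cal H}(\chi')$ be the compact set of two-sided orbits $\xi=(x_j)_{j\in{\bf Z}}$ in $I$ such that $|Df^j(x_{-j})|\ge e^{\chi'j}$ for all $j\ge0$. Write ${\cal H}={\cal H}(\chi_0)$, and let $\tau$ be the shift. For $\xi\in{\cal H}$ and $j\in{\bf Z}$ define
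$$\psi_{\xi,j}(t)=\lim_{n\to\infty}f^{n+j}\big(x_{-n}+t/Df^n(x_{-n})\big)\ ,\qquad H^s_{\xi,j}=\partial_s(A\circ\psi_{\xi,j})$$
The $\psi_{\xi,j}$ are the usual affine parametrizations of unstable manifolds, as in [LM].

By (8), the remote past enters only through a change of the variable $t$ which is uniformly close to the identity on large disks. Hence the limit exists for all real $t$, is real analytic with values in $I$, and depends continuously on $\xi$. For the same reason, if $n_\nu\to\infty$ are $\chi_0$-times of points $y_\nu$, and $f^{n_\nu+j}y_\nu\to x_j$ for every $j$, then
$$f^{n_\nu+j}\big(y_\nu+t/Df^{n_\nu}(y_\nu)\big)\to\psi_{\xi,j}(t)\tag{9}$$
By (H1), after composition with $A$ these limits pass to half derivatives, and to all derivatives of those at $0$. By (H3), no $H^s_{\xi,0}$ is a polynomial.

We call *charts* the maps $\psi_{\xi,0}$, and the maps $t\mapsto f^n(x+t/Df^n(x))$ where $n$ is a $\chi_0$-time of $x$. Charts have derivative $1$ at $0$, and are holomorphic and uniformly bounded on a fixed disk. So (H2) applies to them near $0$ with a uniform $r$.

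Let $\hat p\in{\cal H}$ be periodic, with zeroth coordinate $p$. Let $P$ be twice its period, $\mu=Df^P(p)>1$, and $\psi=\psi_{\hat p,0}$, so that $f^P\psi(t)=\psi(\mu t)$. Fix $q\ge0$, and a small $\epsilon$ such that $(H^\pm_{\hat p,0})^{(q)}$ have no zero with $0<|z|\le\epsilon$. Suppose that charts $\psi_\nu$ satisfy $\psi_\nu(0)=\psi(z_\nu)$ with $0\ne z_\nu\to0$. Define $k_\nu$ by $\epsilon/\mu<|\mu^{k_\nu}z_\nu|\le\epsilon$. Along any subsequence on which $\mu^{k_\nu}z_\nu\to z$, we have
$$f^{k_\nu P}\psi_\nu(t/\mu^{k_\nu})=\psi\big(\mu^{k_\nu}\psi^{-1}\psi_\nu(t/\mu^{k_\nu})\big)\to\psi(z+t)$$
Hence, by (H1), for both signs $s$,
$$\liminf_\nu\ \mu^{-k_\nu(q+1/2)}\,\big|\big(\partial_s(A\circ f^{k_\nu P}\circ\psi_\nu)\big)^{(q)}(0)\big|>0\tag{10}$$

**Properties of $H^s_{\xi,j}$.**

Let $Q=\{q_0,\ldots,q\}$ be a set of consecutive nonnegative integers. Call $\xi\in{\cal H}$ *$Q$-null* if, for some sign $s$, we have $(H^s_{\xi,j})^{(k)}(0)=0$ for all $j\in{\bf Z}$ and $k\in Q$. This is a closed condition. It passes from $\xi$ to each shift of $\xi$ which lies in ${\cal H}$, because shifting only reindexes the $\psi_{\xi,j}$ and rescales $t$. Call $x\in I$ *regular with exponent $\omega$* if ${1\over n}\log\Lambda_n(x)\to\omega>\chi_0$.

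**Lemma C.** *(i) If $\chi'>\chi_0$, every $Q$-null $\xi\in{\cal H}(\chi')$ is periodic.*

*(ii) Let $x$ be regular, $\Theta>1$ and $N_\nu\to\infty$. Suppose that $\Phi_{n,x}^{(k)}(0)\to0$ for $k\in Q$, uniformly for $n\in[N_\nu,\Theta N_\nu]$. Then there are a periodic $\hat p\in{\cal H}$ and, along a subsequence, $\chi_0$-times $m_\nu\in[N_\nu,\Theta N_\nu]$ of $x$ such that $|f^{m_\nu}x-p|\le e^{-\eta m_\nu}$.*

Fix $q_0$. Since ${\cal H}$ is compact and no $H^s_{\xi,0}$ is a polynomial, there are no $Q$-null orbits when $q$ is large. We can thus use descending induction on $q$.

*Statement (i) for $Q$ implies (ii) for $Q$.* Let $\omega$ be the exponent of $x$, and take $\chi'\in(\chi_0,\omega)$. For large $\nu$, the sequence $\Lambda_n(x)e^{-\chi'n}$ sets a record in the middle third of $[N_\nu,\Theta N_\nu]$. This gives a $\chi'$-time $m_\nu$. Along a subsequence, $(f^{m_\nu+j}x)_j$ converges to an element of ${\cal H}(\chi')$. This element is $Q$-null by (9), so it is a periodic orbit $\hat p$.

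We may assume $f^{m_\nu}x\ne p$, and apply (10) to the charts at the times $m_\nu$. For $n=m_\nu+k_\nu P$ we have $\Lambda_n(x)\le C\Lambda_{m_\nu}(x)\mu^{k_\nu}$ by (5). Thus $\Phi^{(q)}_{n,x}(0)$ stays away from $0$, which forces $n>\Theta N_\nu$. So $k_\nu\ge\eta N_\nu$, and $|f^{m_\nu}x-p|\le C\mu^{-k_\nu}$ gives (ii).

*Statement (ii) for $Q\cup\{q+1\}$ implies (i) for $Q$.* Suppose that $\xi\in{\cal H}(\chi')$ is $Q$-null and not periodic. Take $\chi''\in(\chi_0,\chi')$. The integers $m\ge0$ with $\tau^{-m}\xi\in{\cal H}(\chi'')$ have positive lower density. [This is Pliss's argument. The sequence $\log|Df^m(x_{-m})|-\chi''m$ grows at least linearly and has increments bounded above. Take the last time at which it is below a given level.]

Let $K$ be the set of accumulation points of these $\tau^{-m}\xi$ as $m\to\infty$. Its elements are $Q$-null. None of them is a periodic orbit $\hat p$. Indeed $x_{-m}\ne p$ for large $m$, since $\xi$ is not periodic, so (10) would contradict the nullity of the $\tau^{-m}\xi$.

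A weak limit of the averages of the Dirac masses at $\xi,\tau^{-1}\xi,\ldots$ is invariant and gives positive mass to $K$. So does one of its ergodic components, ${\bf P}$. This measure is not carried by a periodic orbit, so the law of the zeroth coordinate has no atoms. The ergodic theorem for $\tau^{-1}$ gives $\omega:=\int\log|f'(x_0)|\,d{\bf P}\ge\chi''$. The ergodic theorem for $\tau$ shows that almost every $x_0$ is regular with exponent $\omega$, and that its orbit is equidistributed for a nonatomic measure.

We can therefore find a sign $s$, such a point $x$, and points $y_\nu\to x$ with $y_\nu\ne x$, so that $x$ and all $y_\nu$ are zeroth coordinates of orbits which are $Q$-null with sign $s$.

Let $y$ be one of these points, $\xi'$ the corresponding orbit, and $\Lambda=\Lambda_n(y)$. The functions $\Phi_{n,y}(u)$ and $\Lambda^{-1/2}H^s_{\xi',n}(u/\Lambda)$ are holomorphic and uniformly bounded on a fixed disk. By (H2), they differ by $O(\Lambda^{-1/2})$ on its real diameter. By interpolation between ${\cal C}^0$ and ${\cal C}^{2k}$, their $k$-th derivatives at $0$ differ by $O(\Lambda^{-1/4})$. Hence
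$$|F_n^{(k)}(y)|\le C\Lambda_n(y)^{k+1/4}\qquad(k\in Q)$$

Write $|y_\nu-x|=e^{-\omega L}$. Let $0.85L\le n\le0.95L$ and $u=\Lambda_n(x)(y_\nu-x)$, so that $|u|=e^{-\omega(L-n)+o(L)}$. The last bound, at $x$ and at $y_\nu$, gives with (5) and Taylor's formula
$$|\Phi_{n,x}^{(q+1)}(0)|\le C\big(\Lambda_n(x)^{-1/4}|u|^{-1}+|u|\big)\to0$$
The derivatives of order $k\in Q$ tend to $0$ too. By (ii), along a sequence of times the orbit of $x$ spends a fixed proportion of its time at distance $o(1)$ from a periodic orbit. This contradicts equidistribution, and the lemma is proved.

**Gaussian windows.**

For a sequence $d=(d_j)_{j\in{\bf Z}}$ write
$$S_L(d,\theta)=\sum_jd_j\,e^{-(j-L)^2/L}e^{ij\theta}$$
A quantity is *exponentially small* in $L$ if it is $O(e^{-\eta L})$ for some $\eta>0$.

**Lemma D.** *Let $L\to\infty$ along a sequence, and let $d$ depend on $L$. Assume that*

• *$|d_j|\le e^{o(L+|j|)}$ uniformly in $j$,*

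• *for some $\eta>0$, $|d_j|\le e^{-\eta(L-j)+o(L)}$ when $(1-\eta)L\le j\le L$,*

• *$S_L(d,\theta)$ is exponentially small, uniformly on a fixed arc.*

*Then there is $\eta_1>0$ such that $|d_j|\le e^{-\eta_1L}$ for $|j-L|\le\eta_1L$ and $L$ large.*

By the first two assumptions, the function $\sum_jd_je^{-(j-L)^2/L}\lambda^{j-\lfloor L\rfloor}$ is bounded by $e^{o(L)}$ on the annulus $e^{-\eta/2}\le|\lambda|\le1$. By the third assumption and the two-constants theorem, it is exponentially small on $|\lambda|=e^{-\eta/4}$. Cauchy's inequalities on that circle prove the lemma.

**Singularities of $\Sigma(\lambda)$.**

We prove the Proposition by taking a right limit of the coefficients, as in [Ag], [BrS], [BMS], at peaks in the sense of Pólya. We then compare this limit with the sequence it came from.

Suppose that $\Sigma$ is holomorphic near the arc $\{Re^{i\theta}:|\theta-\theta_0|\le3\vartheta\}$. For $\kappa>0$ and $h>0$ we have
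$$\sum_n\sigma_nR^ne^{-\kappa(n-m)^2/m}e^{in\theta}=\Big({m\over4\pi\kappa}\Big)^{1/2}\int_{{\rm Im}\,t=h}e^{-m(t^2/4\kappa+it)}\,\Sigma(Re^{i(\theta+t)})\,dt\tag{11}$$
Take $h$ small, and push the part $|{\rm Re}\,t|\le\vartheta$ of the contour down to ${\rm Im}\,t=-h$. On the new contour ${\rm Re}(t^2/4\kappa+it)$ is positive. So (11) is exponentially small in $m$, uniformly for $|\theta-\theta_0|\le2\vartheta$ and for $\kappa$ in compact subsets of $(0,\infty)$.

*Choice of peaks.* Let $v_n=\Lambda_n(b)^{1/2}R^n$, so that $\limsup{1\over n}\log v_n=0$. Let $m\to\infty$ along a sequence with $\log v_m=o(m)$. We shall pass freely to subsequences. Let $n=n(m)$ maximize $v_ne^{-(n-m)^2/m}$. Then $n-m=o(m)$, $\log v_n=o(m)$, and
$$\log(v_{n+j}/v_n)\le\varphi(j):=\big(j^2+2(n-m)j\big)/m$$
The left-hand side is also at most $o(m+|j|)$. Together these bounds give
$$v_{n+j}\le v_ne^{\epsilon_m|j|}\quad(j\ge-n)\ ,\qquad\epsilon_m\to0$$
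Thus $n$ is a $(\chi-2\epsilon_m)$-time of $b$.

We may assume that $(b_{n+j})_j\to\xi\in{\cal H}(\chi)$, that $s=s_n$ is constant, and that $v_{n+j}/v_n\to V_j\le1$. Put $x=x_0$ and $y=b_n$. Then $y\to x$, and we may assume $y\ne x$ because the $b_n$ are distinct. The sequence $\log V_j$ has bounded increments, and $V_j=\Lambda_j(x)^{1/2}R^j$ for $j\ge0$. With $\sigma_l=0$ for $l<0$, (9) gives
$$\beta^m_j:={\sigma_{n+j}R^{n+j}\over v_n}\ \to\ \beta_j:=R^jH^s_{\xi,j}(0)\ ,\qquad|\beta_j|\le CV_j$$
The sequences $\beta_j^me^{-\varphi(j)}$ are uniformly bounded and converge to $\beta$. By (11) with $\kappa=1$, their Fourier series are exponentially small in $m$ for $|\theta-\theta_0|\le2\vartheta$. So the distribution $\sum\beta_je^{ij\theta}$ vanishes for $|\theta-\theta_0|<2\vartheta$.

(G) *For any choice of $L=L(m)\to\infty$, along a subsequence, $S_L(\beta,\theta)$ and $S_L(\beta^m,\theta)$ are exponentially small in $L$ for $|\theta-\theta_0|\le\vartheta$.*

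Indeed, $S_L(\beta,\cdot)$ is the convolution of the above distribution, which has order at most $2$, with the Fourier series of a Gaussian. By Poisson summation this kernel and its first two derivatives are exponentially small at distance $\ge\vartheta/2$ from $0$. If $L=o(m)$, the same argument applies to $\beta^m_je^{-\varphi(j)}$ and the Gaussian $e^{\varphi(j)-(j-L)^2/L}$, whose exponent has leading coefficient $-(1+o(1))/L$ and maximum $o(L)$. If $L\ge m/C$, apply (11) with center $n+L$ and $\kappa=(n+L)/L$.

*The point $x$ is regular with exponent $\chi$.* If $\beta=0$, then $\xi$ is $\{0\}$-null, hence periodic by Lemma C(i). Its exponent is $\chi$, because $\xi\in{\cal H}(\chi)$ and $V_j\le1$.

If $\beta\ne0$ we use de Branges' gap theorem [dB, Theorem 63]:

*Let $K\ge1$ be a function on ${\bf R}$ with $\log K$ uniformly continuous and $\int\log K(t)\,(1+t^2)^{-1}dt=\infty$. If a measure $M$ satisfies $\int K\,d|M|<\infty$, and its Fourier transform vanishes on an interval, then $M=0$.*

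Take $M=\sum\beta_j\phi(j)\delta_j\ne0$, where $\phi$ is a Schwartz function whose Fourier transform has small support near $0$. Let $\log K$ interpolate $-\log V_j$ linearly. The theorem shows that $\sum_{j\ge1}j^{-2}|\log V_j|<\infty$. Since the increments are bounded, $\log V_j=o(j)$, as claimed.

*Comparison of $y$ with $x$.* By (H2), applied to charts, we have uniformly for $j\ge0$
$$\beta^m_j=R^j\big(F_j(y)+O(1)\big)\ ,\qquad\beta_j=R^j\big(F_j(x)+O(1)\big)$$
Write $|y-x|=e^{-\chi L}$ and $t_j=\Lambda_j(x)(y-x)$, so that $|t_j|=e^{-\chi(L-j)+o(L)}$ for $0\le j\le L$. When $|t_j|\le\delta/8$,
$$d_j:=\beta_j^m-\beta_j=V_j\big(\Phi_{j,x}(t_j)-\Phi_{j,x}(0)\big)+O(R^j)$$
For the other $j\le L$ we have $L-j=o(L)$. Thus $|d_j|\le e^{-\chi(L-j)+o(L)}$ for $2L/3\le j\le L$. By (G) and Lemma D, $d_j$ is exponentially small for $|j-L|\le\eta_1L$. Hence, if $\eta_2$ is small enough,
$$|\Phi'_{j,x}(0)|\le e^{-\eta L}|t_j|^{-1}+C|t_j|\to0\qquad\hbox{for }\eta_2L\le L-j\le2\eta_2L$$

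Lemma C(ii), with $Q=\{1\}$, gives a periodic $\hat p$ and a $\chi_0$-time $l$ of $x$ in this range, such that $f^lx-p$ is exponentially small in $L$. By (5), so is $f^ly-p$. The regular point $x$ follows the orbit of $p$ for a time proportional to $L$, so $\mu=Df^P(p)=e^{\chi P}$.

*Comparison of $y$ with $p$.* Write $f^ly=\psi_{\hat p,0}(z)$ with $z$ small. We have $z\ne0$, since the postcritical orbit is infinite. Define $L'$ by $|z|=e^{-\chi(L'-l)}$, so that $L'-l\ge\eta L'$.

We may assume that $s'=s\,{\rm sgn}\,Df^l(x)$ is constant. Write $H_j=H^{s'}_{\hat p,j}$. Applying (H2) to the chart of $x$ at time $l$, and to $\psi_{\hat p,0}$, we get for $j\ge l$
$$\beta^m_j=\Gamma R^{j-l}\big(H_{j-l}(z)+O(1)\big)\ ,\qquad\Gamma\asymp V_l=e^{o(L')}$$
with $\Gamma$ independent of $j$.

Since $H_{j+P}(u)=R^{-P}H_j(\mu u)$, the sequence $\tilde\beta_j=R^{j-l}H_{j-l}(0)$ has period $P$. So $S_{L'}(\tilde\beta,\theta)$ is exponentially small on every closed arc avoiding the $P$-th roots of unity. For $j=l+kP+r$, with $k\ge0$ and $0\le r<P$, we have
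$$\tilde d_j:=\beta^m_j-\Gamma\tilde\beta_j=\Gamma\Big(R^r\big(H_r(\mu^kz)-H_r(0)\big)+O(R^{j-l})\Big)$$
This is bounded by $e^{-\chi(L'-j)+o(L')}$ when $l+{2\over3}(L'-l)\le j\le L'$. By (G) and Lemma D, $\tilde d_j$ is exponentially small in $L'$ for $j=L'+O(1)$.

Choose $\epsilon>0$ such that $H_0(u)\ne H_0(0)$ for $0<|u|\le\epsilon$. Choose $k$ with $\epsilon/\mu<|\mu^kz|\le\epsilon$. Then $j=l+kP=L'+O(1)$, while $|\tilde d_j|\ge\Gamma/C=e^{o(L')}$. This contradiction proves the Proposition.

**Localizing the vector field.**

We prove (b). By (7) for $k=0$ and the Proposition, the series
$$\Psi_0(\lambda)=\sum_n\lambda^nT_0(1,A\circ f^n)$$
has the natural boundary $|\lambda|=R$. Suppose that (b) fails for a set of $X$ of second category.

For each such $X$ we may take the path of continuation to be a polynomial $\ell:[0,1]\to\{|\lambda|<1\}$, with coefficients in ${\bf Q}+i{\bf Q}$, such that $\ell(0)=0$, $|\ell(1)|>R$, and $\ell'$ has no zero on $[0,1]$. Then $\Psi_X\circ\ell$ extends holomorphically to the $1/m$-neighborhood $\Omega$ of $[0,1]$, with bound $m$, for some integer $m$. We may assume $\sup_\Omega|\ell|<1$.

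For given $\ell$ and $m$, the set of these $X$ is closed by Montel's theorem. One such set therefore has an interior point. By linearity there is $r$ such that
$$\sup_\Omega|\Psi_X\circ\ell|\le C\|X\|_{{\cal C}^r}\qquad\hbox{for all }X\in{\cal C}^\infty(I)$$

Let $\phi$ be smooth and even, with $0\le\phi\le1$, equal to $1$ near $0$, and supported in $[-1,1]$. Put $X_N(x)=\phi(e^N(x-b))$. Fix $K$, and then $K'$ much larger. By the recurrence assumption, for large $N$ we have $|b_k-b|\ge2e^{-N}$ when $1\le k\le K'N$. With $W=A\circ f^n$, (2) then gives
$$|T_0(1-X_N,W)|\le Ce^{N/2}\ ,\qquad|T_k(X_N,W)|\le C|D_k|^{-1/2}e^{N/2}\quad(1\le k\le K'N)$$
For $k>K'N$ we use $|T_k(X_N,W)|\le C^{n+1}|D_k|^{-1/2}$. So the coefficients of $\Psi_{X_N}-\Psi_0$ of order $n\le KN$ are $O(e^{N/2})$. Let $P_N$ be the polynomial which they form.

The function $G_N=(\Psi_{X_N}-P_N)\circ\ell$ is $O(e^{(r+1)N})$ on $\Omega$, and agrees with $\Psi_0\circ\ell$ to order $KN$ at $0$. By the Schwarz lemma in $\Omega$, on a smaller neighborhood of $[0,1]$ we have
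$$|G_{N+1}-G_N|\le Ce^{(r+1)N-\eta KN}$$
with $\eta$ independent of $K$. For large $K$ the $G_N$ converge there, and continue $\Psi_0$ along $\ell$. This contradiction proves (b).

**Absence of meromorphic extension.**

The poles of a meromorphic extension could depend on $X$ or $A$. We deal with this by an argument modelled on Kaplansky's for locally algebraic operators.

**Lemma E.** *Let $\kappa_n$ be continuous linear forms on a real Fréchet space $E$. Suppose that, for $e$ in a set of second category, $\sum\kappa_n(e)\lambda^n$ extends meromorphically to a disk about $0$ of radius $>T$. Then there are real $p_0\ne0,p_1,\ldots,p_d$ and a continuous seminorm such that*
$$\Big|\sum_jp_j\kappa_{n+j}(e)\Big|\le T^{-n}\|e\|\qquad\hbox{for all }n\hbox{ and }e$$

For each $e$, the real polynomials $\sum p_jz^j$ with $\sum p_j\kappa_{n+j}(e)=O(T^{-n})$ form an ideal. It is nonzero for $e$ in the given set. Consider the set of $e$ admitting such a polynomial of degree $\le m$, with $\sum|p_j|=1$ and implied constant $\le m$. This set is closed, so for some $m$ it has an interior point. By linearity, the ideal of every $e\in E$ has a monic generator $\Pi_e$ of degree $\le2m$.

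Choose $e_0$ for which this degree is maximal. Given $e$, all the $\Pi_{e_0+te}$ divide $\Pi_{e_0}\Pi_e$, so two of them coincide. Their common value is divisible by $\Pi_{e_0}$ and by $\Pi_e$. By maximality it equals $\Pi_{e_0}$. Thus $\Pi_{e_0}$ works for all $e$. Removing a power of $z$ and applying the Banach-Steinhaus theorem proves the lemma.

*Proof of (c).* Suppose that (c) fails. Apply Lemma E to $A\in{\cal C}^1(I)$ with $T=e^{2M}$, where $M$ is large. Let $k_0$ be the least index with $X(b_{k_0})\ne0$. With $\phi$ as in the previous section, put
$$m=n+k_0\ ,\qquad r=e^{-2Mn}\ ,\qquad A(x)=r^{1/2}\phi\big((x-b_m)/r\big)\ ,\qquad W_j=A\circ f^{n+j}$$
Since $\|A\|_{{\cal C}^1}\le Ce^{Mn}$,
$$\sum_{j=0}^dp_j\sum_kT_k(X,W_j)\to0\qquad(n\to\infty)\tag{12}$$

For large $n$ we have $|W_j'|\le C^nr^{-1/2}$ and $\int_I|W_j'|\le C^nr^{1/2}$, with $C$ independent of $M$. Splitting the integral at $|x-b_k|=r$ gives $|T_k(X,W_j)|\le C^n|D_k|^{-1/2}$. So the terms of (12) with $k>Kn$ are negligible, for some $K$ independent of $M$.

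Suppose that $|b_l-b_m|\ge2r^{1/2}$ for all $l\ne m$ with $n\le l\le(K+2)n$.

• If $k\le Kn$ and $k+j\ne k_0$, then $W_j$ vanishes within $C^{-n}r^{1/2}$ of $b_k$. Hence $|T_k(X,W_j)|\le C^nr^{1/4}$.

• If $k+j=k_0$, then (6) and (H2) give $T_k(X,W_j)=u_k|D_m|^{1/2}\partial_+\phi(0)+O(C^nr^\alpha)$. Here $\partial_+\phi(0)<0$, and $u_k\ne0$ only for $k=k_0$, $j=0$.

For $M$ and $n$ large this contradicts (12). So there is an integer $K_1$, independent of $M$, such that every large $m$ has a partner $l\ne m$ with
$$m-k_0\le l\le K_1m\ ,\qquad|b_l-b_m|\le e^{-Mm/2}$$

By (1), if $M$ is large, $b_{l+j}$ and $b_{m+j}$ lie on the same side of $c$ for $0\le j\le10K_1m$. Thus the itinerary of $b$, restricted to the times $[m,10K_1m]$, has least period $\pi_m\le K_1m$.

Two consecutive windows overlap in at least $\pi_m+\pi_{m+1}$ symbols. By the theorem of Fine and Wilf [FW], a word of that length with these two periods also has period $\gcd(\pi_m,\pi_{m+1})$. This is then a period of both windows, so $\pi_m=\pi_{m+1}$. The itinerary of $b$ is therefore eventually periodic. Since the preimages of $c$ are dense, $b$ is preperiodic, contrary to assumption.

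*Proof of (d).* We no longer assume $\underline\chi>0$. If the conclusion of (d) fails, Lemma E gives $T>1$, $r\ge1$ and $B=\sum p_jA\circ f^j$, with $p_0\ne0$, such that
$$\Big|\int_I\rho\,X\,(B\circ f^n)'\,dx\Big|\le CT^{-n}\|X\|_{{\cal C}^r}\tag{13}$$
The analytic function $B$ is not constant. Otherwise $p_0A'=-\sum_{j\ge1}p_j(A\circ f^j)'$, and induction on $m$ would show that $A'$ vanishes on $f^{-m}c$ for all $m$, hence everywhere.

The density $\rho$ is bounded below by a positive constant on some interval [Ke]. That interval contains a preimage of $c$, so by invariance $\rho$ is bounded below on an open neighborhood $J$ of $c$.

Let $p\in J$ satisfy $f^Pp=p$ and $\mu=Df^P(p)>1$. The maps $u\mapsto f^{kP}(p+u/\mu^k)$ converge near $0$ to the linearizing map $\psi$. Take $X(x)=\phi_1(\mu^k(x-p))$, where $\phi_1\ge0$ is a smooth bump supported in a small interval on which $(B\circ\psi)'\ne0$. For $n=kP$ the left-hand side of (13) stays away from $0$, while $\|X\|_{{\cal C}^r}\le C\mu^{rk}$. Hence $\mu^{1/P}\ge T^{1/r}$.

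The periodic orbits which avoid $J$ have exponents bounded below by a positive constant, by Mañé's theorem [MS, Chapter III]. So this holds for all periodic orbits. For a unimodal map with negative Schwarzian derivative and nonflat critical point, that property implies the Collet-Eckmann condition [NS]. Thus $\underline\chi>0$, which proves (d) and completes the proof of the theorem.

**References.**

[Ag] S. Agmon. "Sur les séries de Dirichlet." Ann. Sci. École Norm. Sup. (3) **66**, 263-310(1949).

[AM] A. Avila, C.G. Moreira. "Statistical properties of unimodal maps: physical measures, periodic orbits and pathological laminations." Publ. Math. IHES **101**, 1-67(2005).

[BL] A.M. Blokh, M.Yu. Lyubich. "Measurable dynamics of S-unimodal maps of the interval." Ann. Sci. École Norm. Sup. (4) **24**, 545-573(1991).

[BMS] V. Baladi, S. Marmi, D. Sauzin. "Natural boundary for the susceptibility function of generic piecewise expanding unimodal maps." Ergodic Theory Dynam. Systems **34**, 777-800(2014).

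[BrS] J. Breuer, B. Simon. "Natural boundaries and spectral theory." Adv. Math. **226**, 4902-4920(2011).

[BS] V. Baladi, D. Smania. "Fractional susceptibility functions for the quadratic family: Misiurewicz-Thurston parameters." Commun. Math. Phys. **385**, 1957-2007(2021).

[dB] L. de Branges. "Hilbert Spaces of Entire Functions." Prentice-Hall, 1968.

[FW] N.J. Fine, H.S. Wilf. "Uniqueness theorems for periodic functions." Proc. Amer. Math. Soc. **16**, 109-114(1965).

[GSS] J. Graczyk, D. Sands, G. Świątek. "La dérivée schwarzienne en dynamique unimodale." C. R. Acad. Sci. Paris Sér. I **332**, 329-332(2001).

[JR] Y. Jiang, D. Ruelle. "Analyticity of the susceptibility function for unimodal Markovian maps of the interval." Nonlinearity **18**, 2447-2453(2005).

[Ke] G. Keller. "Exponents, attractors and Hopf decompositions for interval maps." Ergodic Theory Dynam. Systems **10**, 717-744(1990).

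[LM] M. Lyubich, Y. Minsky. "Laminations in holomorphic dynamics." J. Differential Geom. **47**, 17-94(1997).

[MS] W. de Melo, S. van Strien. "One-Dimensional Dynamics." Springer, 1993.

[NS] T. Nowicki, D. Sands. "Non-uniform hyperbolicity and universal bounds for S-unimodal maps." Invent. Math. **132**, 633-680(1998).

[NvS] T. Nowicki, S. van Strien. "Invariant measures exist under a summability condition for unimodal maps." Invent. Math. **105**, 123-136(1991).

[Ru1] D. Ruelle. "Differentiating the absolutely continuous invariant measure of an interval map $f$ with respect to $f$." Commun. Math. Phys. **258**, 445-453(2005).

[Ru2] D. Ruelle. "Structure and $f$-dependence of the a.c.i.m. for a unimodal map $f$ of Misiurewicz type." Commun. Math. Phys. **287**, 1039-1070(2009).
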